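\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\def\qed{\hfill$\blacksquare$}

\begin{document}

\title[No three rays share a direction]{No three geodesic rays share a direction in Euclidean first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the planar Euclidean first-passage percolation (FPP) model of Howard and Newman, a fixed direction almost surely carries one geodesic ray from each point, while a random dense set of directions carries more than one. We prove that almost surely no direction carries three rays from the same point, and that no direction has more than two Busemann functions. Consequently, in competition from finitely many sources, every species that survives takes a sector of positive angle. We also prove an exact formula: for three species started around a typical Voronoi vertex, the set of starting times for which all three reach a given arc of directions of length $\theta$ has mean area $\mu^2(\theta-\sin\theta)/2$, where $\mu$ is the time constant. The bounds on rays and Busemann functions also hold for FPP on $\Z^2$ with absolutely continuous, unbounded weights of finite variance, with no assumption on the limit shape. The method replaces the union bound over directions by a deterministic packing inequality.
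\end{abstract}

\maketitle

\section{Introduction}

Howard and Newman \cite{HN97} constructed a rotationally invariant version of first-passage percolation (FPP) from a Poisson point process $Q$ of unit intensity. We work in $\R^2$ and fix $\alpha\ge2$. A path is a sequence $\pi=(q_0,\dots,q_k)$ of points of $Q$, and its passage time is
\[
T(\pi)=\sum_{i=1}^k\|q_i-q_{i-1}\|^\alpha .
\]
For $q,q'\in Q$, let $T(q,q')$ be the infimum of $T(\pi)$ over paths from $q$ to $q'$. A path attaining it is a \emph{geodesic}. For $x,y\in\R^2$ put $T(x,y)=T(q(x),q(y))$, where $q(x)$ is a point of $Q$ nearest to $x$. A \emph{ray} is an infinite sequence $(q_0,q_1,\dots)$ of distinct points all of whose finite segments are geodesics. It has \emph{direction} $u$ if $q_k/\|q_k\|\to u$.

A principal use of bounds on $T(0,x)-\mu\|x\|$, where $\mu$ is the time constant, is to describe rays. Howard and Newman \cite{HN01} used such bounds to show that every ray has a direction and that every direction occurs. The bounds have since been sharpened for this and related models. Damron and Wang \cite{DW} reduced the cost of the union bounds behind the estimate of the nonrandom error, and further progress appears in \cite{BSS,AB}.

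For a fixed direction the description is complete: almost surely there is one ray from each point, and all these rays coalesce. This cannot hold for all directions at once, because wherever two rays from a point separate, the gap between them produces a direction with two rays. The basic question about these exceptional directions is the following.
\[
\text{\emph{Can a direction carry three rays from the same point?}}
\]
To exclude this by a union bound, one would need three separate rays to fall in a given arc of length $\theta$ with probability $o(\theta)$. The available fluctuation bounds do not seem to give such an estimate.

We show that the answer is no (Theorem~\ref{thm:rays}), and prove the corresponding statement for Busemann functions (Theorem~\ref{thm:busemann}). No new fluctuation estimate is needed. We start three competing species around each Voronoi vertex and regard their starting times as free parameters. Planarity forces the sets of parameters that separate three distant targets to pack, with multiplicity at most two, into a rectangle. For targets at infinity the packing becomes a tiling, and we obtain an exact formula (Theorem~\ref{thm:sum}) in which an arc of length $\theta$ has weight of order $\theta^3$.

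We next recall the known results that we use and discuss related work. The theorems are stated in Section~\ref{sec:main}.

\subsection{Background}

\begin{thm}[\cite{HN97,HN01}]\label{thm:HN1}
There is $\mu\in(0,\infty)$ such that the following hold almost surely.
\begin{enumerate}[(i)]
\item Any two points $q,q'\in Q$ are joined by a unique geodesic $M(q,q')$.
\item $T(0,x)/\|x\|\to\mu$ as $\|x\|\to\infty$.
\item Let $q\in Q$ and $\eps>0$. For all but finitely many $x\in Q$, the angle between $x-q$ and $y-q$ is at most $\eps$ whenever $x\in M(q,y)$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{HN97,HN01}]\label{thm:HN2}
\leavevmode
\begin{enumerate}[(i)]
\item Almost surely, every ray has a direction, and from every $q\in Q$ there is a ray in every direction. The directions with at least two rays from $q$ are dense.
\item For each fixed $u$, almost surely any two rays with direction $u$ coalesce.
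\end{enumerate}
\end{thm}

The closest earlier results concern directed models. For exponential last-passage percolation, Coupier \cite{Cou} excluded three rays with a common direction, using explicit formulas for the TASEP speed process \cite{AAV} and a local modification. The full structure of rays in that model is described in \cite{JRS}, and the ``no three geodesics'' problem for the directed landscape was solved in \cite{Bus}. Rays with a common direction in the planar corner growth model are also the subject of the recent preprint \cite{CGM}, which is not used here. For lattice FPP, the absence of doubly infinite geodesics was recently announced in \cite{OAI}. We know of no earlier answer to the question above in an undirected model.

Several ingredients of the proof have antecedents. The scheme of a planar count followed by a local modification goes back to Burton and Keane \cite{BK}, and was brought to FPP by Licea and Newman \cite{LN}. Our count is quadratic in the length of the boundary, where theirs is linear. The fact that three weighted Voronoi regions of a planar graph meet in at most two faces is standard in the study of planar graph algorithms \cite{GKMSW}. Computing an area from boundary distances by means of their cyclic order is the idea of Ivanov's filling theorem \cite{Iva}. Finally, Theorem~\ref{thm:sum} can be viewed as a second-order version of the averaging of Busemann increments by which Garet and Marchand \cite{GM} and Hoffman \cite{Hof} proved coexistence.

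\medskip
\textbf{Notation:} $\|\cdot\|$ is the Euclidean norm and $|\cdot|$ is area. A path is identified with the polygonal curve through its points when convenient. A \emph{tail} of a ray is the part of it from some vertex on. A \emph{cell} is a closed Voronoi cell of $Q$. The letter $C$ denotes constants that depend only on $\alpha$.

\section{Main results}\label{sec:main}

Let $S\subset Q$ be finite and nonempty, and write $T(S,x)=\min_{s\in S}T(s,x)$. The \emph{territory} of $s\in S$ is $\{x\in Q:T(s,x)=T(S,x)\}$. An \emph{$S$-ray} is a ray that starts at some $s\in S$ and stays in the territory of $s$. For $S=\{q\}$ these are just the rays from $q$.

\begin{thm}\label{thm:rays}
Almost surely, for every finite $S\subset Q$ and every direction $u$, there are at most two $S$-rays with direction $u$. In particular, no three rays from one point have the same direction.
\end{thm}

By Theorem~\ref{thm:HN2}(i), the number two is attained. To compare rays with arbitrary starting points, define the \emph{Busemann function} of a ray $\gamma=(q_0,q_1,\dots)$ as the decreasing limit
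\[
B_\gamma(x)=\lim_{k\to\infty}\,[T(x,q_k)-T(q_0,q_k)],\qquad x\in Q .
\]
Two functions are called \emph{equivalent} if they differ by a constant.

\begin{thm}\label{thm:busemann}
The following hold almost surely.
\begin{enumerate}[(i)]
\item For every direction $u$, the rays with direction $u$ have at most two inequivalent Busemann functions. Denote representatives by $B_u$ and $B_u'$, with $B_u=B_u'$ if there is only one.
\item The set $\Xi$ of directions with two is at most countable.
\item If $\|y_n\|\to\infty$ and $y_n/\|y_n\|\to u$, then every pointwise subsequential limit of $T(\cdot,y_n)-T(0,y_n)$ has the form $\min\{B_u+a,\,B_u'+a'\}$ with $a,a'\in(-\infty,\infty]$. In particular, the full limit exists simultaneously for all $u\notin\Xi$.
\end{enumerate}
\end{thm}

Territories describe species that grow from the points of $S$ at equal speeds. The next result says that a species cannot survive with density zero.

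\begin{thm}\label{thm:sector}
Almost surely, for every finite $S\subset Q$, each infinite territory contains all but finitely many of the points of $Q$ in some sector of positive angle.
\end{thm}

We now allow different starting times. A vertex $v$ of the Voronoi tessellation has three nearest points $q_1,q_2,q_3\in Q$, which we call its \emph{neighbors}. For $c=(c_1,c_2,c_3)$, the \emph{$c$-territory of type $i$} is
\[
\{x\in Q:\ c_i+T(q_i,x)\le c_j+T(q_j,x)\text{ for }j=1,2,3\}.
\]
A \emph{$c$-ray of type $i$} is a ray from $q_i$ that stays in this set. Only differences of the $c_i$ matter, so we take $c$ in $W=\R^3/\R(1,1,1)$. Area on $W$ is Lebesgue measure in the coordinates $(c_1-c_3,c_2-c_3)$; it is invariant under permutations of the indices. For a closed arc $I$ of the unit circle, put
\[
\cC_v(I)=\{c\in W:\text{ for each $i$ there is a $c$-ray of type $i$ with direction in }I\}.
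\]

\begin{thm}\label{thm:sum}
If $I$ has length $\theta\in(0,2\pi]$, then
\[
\E\sum_{v\in[0,1)^2}|\cC_v(I)|=\mu^2(\theta-\sin\theta),
\]
where the sum is over Voronoi vertices.
\end{thm}

Voronoi vertices have intensity two. Thus the set of starting times for which the three species around a typical vertex coexist has mean area exactly $\pi\mu^2$.

Our last result concerns the standard lattice model, in which the passage time of a nearest-neighbor path is the sum of i.i.d.\ nonnegative weights of its edges; see \cite{ADH}.

\begin{thm}\label{thm:lattice}
Theorems~\ref{thm:rays} and~\ref{thm:busemann}(i) hold for FPP on $\Z^2$ if the law of the weights is absolutely continuous, has unbounded support, and has finite variance.
\end{thm}

\begin{rem}
We do not prove that two rays with equivalent Busemann functions must coalesce, or that $\Xi$ is nonempty. Planarity is essential to the method, which therefore does not cover $1<\alpha<2$ or higher dimensions. It gives no new bound on the fluctuations of $T$.
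\end{rem}

The proof has three steps.
\begin{itemize}
\item \textbf{Step 1 (Counting):} At each Voronoi vertex, the set of $c$ for which all three types have a ray in a common direction has area zero.
\item \textbf{Step 2 (Deletion):} Three disjoint rays with a common direction can be made to start around one Voronoi vertex by deleting finitely many points. Together with Step 1 this gives Theorems~\ref{thm:rays}--\ref{thm:sector}.
\item \textbf{Step 3 (Tiling):} For three fixed directions, the count of Step 1 is exact. Summing over a triangulation of $I$ gives Theorem~\ref{thm:sum}.
\end{itemize}

\textbf{Organization of the paper:} Section~\ref{sec:prelim} collects geometric facts. The three steps are carried out in Sections~\ref{sec:count}, \ref{sec:delete} and~\ref{sec:tile}. The lattice model is treated in Section~\ref{sec:lattice}.

\section{Preliminary Results}\label{sec:prelim}

Almost surely, no four points of $Q$ lie on a circle, the cells are bounded convex polygons forming a locally finite family, and
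\begin{equation}\label{eq:void}
\sup_{\|x\|\le n}\|x-q(x)\|=o(n).
\end{equation}
Also, almost surely two self-avoiding paths with different edge sets have different passage times. Indeed, the difference is a nonzero real-analytic function of the distinct points involved, so its zero set is Lebesgue null. It follows that the territories of a finite set $S$ are disjoint, and that distinct $S$-rays have disjoint tails.

Let $G$ be the graph on $Q$ whose edges are the segments used by some geodesic. For a Voronoi vertex $v$, let the \emph{tripod} $Y_v$ be the union of the three \emph{legs} $[v,q_i]$.

\begin{lem}\label{lem:planar}
An edge of $G$ meets only the cells of its two endpoints, and the edges at $q$ have length $o(\|q\|)$ as $\|q\|\to\infty$. The edges of $G$ and the legs of all tripods together form a locally finite plane graph.
\end{lem}

\textbf{Proof:} Let $[q,q']$ be an edge of $G$. If another point $p\in Q$ were in the closed disc with diameter $[q,q']$, then $\|q-p\|^2+\|p-q'\|^2\le\|q-q'\|^2$. The same inequality would hold with exponent $\alpha\ge2$, contradicting uniqueness of geodesics. So the disc contains no other point of $Q$, and \eqref{eq:void} gives the bound on lengths.

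If $z$ is on the half of the edge adjacent to $q$, then the closed disc with center $z$ and radius $\|z-q\|$ lies in the disc above. Hence this half-edge is a radial segment of the cell of $q$, and it ends at a boundary point belonging to exactly two cells. A leg is a radial segment of a cell ending at a point belonging to three cells. Radial segments of a convex cell that end at different boundary points meet only at its center. \qed

We need two topological facts. The second is the Knaster--Kuratowski--Mazurkiewicz form of Sperner's lemma.

\begin{lem}\label{lem:top}
\leavevmode
\begin{enumerate}[(i)]
\item Let $u_1,u_2,u_3,u_4$ be distinct directions in cyclic order. Suppose that a path-connected set $A\subset\R^2$ contains curves tending to infinity with directions $u_1,u_3$, and that a path-connected set $A'$ contains such curves with directions $u_2,u_4$. Then $A\cap A'\ne\emptyset$.
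\item Suppose that closed sets $R_1,R_2,R_3$ cover a triangle with corners $z_1,z_2,z_3$, that $z_i\in R_i$, and that $[z_i,z_j]\subset R_i\cup R_j$ for all $i,j$. Then $R_1\cap R_2\cap R_3$ meets the triangle.
\end{enumerate}
\end{lem}

For (i), stop the four curves when they first leave a large disc. This gives two curves in the disc whose endpoints alternate on its boundary, and such curves intersect.

\begin{lem}\label{lem:limit}
Let $q\in Q$. If $y_n\in Q$, $\|y_n\|\to\infty$ and $y_n/\|y_n\|\to u$, then a subsequence of $M(q,y_n)$ converges to a ray with direction $u$. The same holds for a sequence of rays from $q$ whose directions converge to $u$.
\end{lem}

\textbf{Proof:} Since $G$ is locally finite, a subsequence converges to a ray. Each vertex $x$ of this ray lies on $M(q,y_n)$ for infinitely many $n$. By Theorem~\ref{thm:HN1}(iii), the angle between $x-q$ and $u$ is at most $\eps$ for all but finitely many such $x$. For the second statement, apply the first to long initial segments of the rays. \qed

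Call $H:Q\to\R$ \emph{Lipschitz} if $|H(x)-H(y)|\le T(x,y)$ for all $x,y$. The function $B_\gamma$ is Lipschitz, and along $\gamma$ it decreases by exactly the passage time.

\begin{lem}\label{lem:sup}
If $\gamma=(q_0,q_1,\dots)$ is a ray and $H$ is Lipschitz, then $(H-B_\gamma)(q_k)$ is nondecreasing in $k$ and converges to $\sup_Q(H-B_\gamma)$.
\end{lem}

\textbf{Proof:} Monotonicity holds because $H$ cannot decrease faster than $B_\gamma$ along $\gamma$. For any $x$,
\[
H(x)\le T(x,q_k)+H(q_k)=[T(x,q_k)-T(q_0,q_k)]+(H-B_\gamma)(q_k).
\]
Now let $k\to\infty$. \qed

\begin{lem}\label{lem:open}
Let $\gamma_1,\dots,\gamma_m$ be rays with pairwise inequivalent Busemann functions. If the points $q_i\in\gamma_i$ are all far enough along their rays, then there is a nonempty open set of $c\in\R^m$ such that
\[
c_j+T(q_j,x)<c_i+T(q_i,x)
\]
whenever $i\ne j$ and $x$ is on the tail of $\gamma_j$ from $q_j$. In particular, these tails are disjoint.
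\end{lem}

\textbf{Proof:} Write $B_i=B_{\gamma_i}$. Choose a finite subset of $Q$ on which no difference $B_j-B_i$ with $i\ne j$ is constant, and let $b_i$ be the average of $B_i$ over it. Then $b_j-b_i<\sup(B_j-B_i)$. By Lemma~\ref{lem:sup}, $b_j-b_i<(B_j-B_i)(q_i)$ once $q_i$ is far enough along $\gamma_i$. So the inequalities
\[
c_j+B_j(q_j)<c_i+B_j(q_i),\qquad i\ne j,
\]
hold for $c_i=b_i-B_i(q_i)$, and for all nearby $c$. For $x$ on the tail of $\gamma_j$, they give
\[
c_j+T(q_j,x)=c_j+B_j(q_j)-B_j(x)<c_i+B_j(q_i)-B_j(x)\le c_i+T(q_i,x).
\]
\qed

The last lemma of this section exchanges the roles of sources and targets. Let $H=(H_1,H_2,H_3)$ be three functions on $Q$; one should think of $H_j$ as the passage time to a target. For $\ell\in W$, define the disjoint sets
\[
Z_j(\ell)=\{x\in Q:\ H_j(x)-\ell_j<H_k(x)-\ell_k\text{ for }k\ne j\},\qquad j=1,2,3 .
\]
For a Voronoi vertex $v$ with neighbors $q_1,q_2,q_3$, define two subsets of $W$:
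\begin{itemize}
\item $\cS_v(H)$ is the set of $c$ such that each of the three functions $i\mapsto c_i+H_j(q_i)$ has a unique minimizer, and the three minimizers are different;
\item $\cP_v(H)$ is the set of $\ell$ such that $v$ has a neighbor in each $Z_j(\ell)$.
\end{itemize}

\begin{lem}\label{lem:dual}
We have $|\cS_v(H)|=|\cP_v(H)|$. Moreover, if $\ell\in\cP_v(H)$, then
\begin{equation}\label{eq:range}
\min_i(H_j-H_k)(q_i)\le\ell_j-\ell_k\le\max_i(H_j-H_k)(q_i)\qquad\text{for all }j,k.
\end{equation}
\end{lem}

\textbf{Proof:} Each set is a disjoint union of six pieces, one for each matching of the neighbors with the functions. Consider the matching of $q_j$ with $H_j$; the others are identical up to labels. The substitution $\ell_j=c_j+H_j(q_j)$ preserves area. For $j\ne k$, it turns the inequality
\[
c_k+H_k(q_k)<c_j+H_k(q_j)\qquad\text{into}\qquad H_j(q_j)-\ell_j<H_k(q_j)-\ell_k .
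\]
Hence it maps one piece onto the other. The inequalities on the right also give $(H_j-H_k)(q_j)<\ell_j-\ell_k<(H_j-H_k)(q_k)$, which implies \eqref{eq:range}. \qed

\section{The Counting Step}\label{sec:count}

For a direction $u$, $0<\theta\le1/10$ and $r>0$, let $K(u,\theta,r)$ be the union of the closed disc of radius $r$ about the origin and the closed cone of points making angle at most $\theta$ with $u$. Let $\cA_v(\theta,r)$ be the set of $c\in W$ for which there are a direction $u$ and three $c$-rays, one of each type, such that these rays and $Y_v$ lie in $v+K(u,\theta,r)$. By compactness, this is equivalent to the same condition for paths with $k$ edges, for every $k$. So it is jointly measurable in $c$ and $Q$. Put
\[
\cN_v=\bigcap_{\theta>0}\ \bigcup_{r>0}\cA_v(\theta,r).
\]
This set contains every $c$ for which the three types have rays with directions in arbitrarily short arcs. In particular, it contains every $c$ for which they have rays with a common direction. This section proves the following estimate.

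\begin{lem}\label{lem:count}
For all $\theta$ and $r$ as above,
\[
\E\sum_{v\in[0,1)^2}|\cA_v(\theta,r)|\le C\theta .
\]
Consequently, almost surely $|\cN_v|=0$ for every Voronoi vertex $v$.
\end{lem}

We begin with the packing inequality.

\begin{lem}\label{lem:pack}
Let $y_1,y_2,y_3\in Q$ and $H_j=T(\cdot,y_j)$. Then, summing over all Voronoi vertices in the plane,
\[
\sum_v|\cS_v(H)|\le8\,T(y_1,y_2)\,T(y_2,y_3).
\]
\end{lem}

\textbf{Proof:} Fix $\ell$. If $x\in Z_j(\ell)$, then $M(x,y_j)\subset Z_j(\ell)$, because no $H_k$ decreases faster than $H_j$ along this geodesic. So the three sets $Z_j(\ell)$ are disjoint and each is connected in $G$. Suppose that $\ell\in\cP_v(H)$ for three different vertices $v$. Their tripods, together with finite connected subgraphs of the three sets, would form a plane graph with a $K_{3,3}$ minor. This is impossible, so each $\ell$ lies in at most two of the sets $\cP_v(H)$.

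By \eqref{eq:range} and the triangle inequality, all these sets lie in
\[
\{\ell:\ |\ell_1-\ell_2|\le T(y_1,y_2),\ |\ell_3-\ell_2|\le T(y_2,y_3)\},
\]
which has area $4\,T(y_1,y_2)\,T(y_2,y_3)$. Lemma~\ref{lem:dual} completes the proof. \qed

Next we choose the targets. Fix $n\ge\max\{4r,1/\theta\}$, and let $\sigma$ be the circle of radius $n$ about the origin. Take a deterministic family $\mathcal J$ of at most $7/\theta$ closed arcs of $\sigma$, each of length $10\theta n$, whose initial points are spaced at most $\theta n$ apart. Almost surely $\sigma$ contains no point of $Q$ and no Voronoi vertex, it is tangent to no edge of $G$ or of the tessellation, and the endpoints of the arcs are interior to cells.

For $J\in\mathcal J$, let $y^J_0,\dots,y^J_{N_J}$ be the centers of the cells visited by $J$, in order and with repetitions. Put
\[
\Lambda_J=\sum_{m=0}^{N_J-1}T(y^J_m,y^J_{m+1}).
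\]
Call $c$ \emph{generic} for $v$ if the three $c$-territories are disjoint. This excludes only countably many lines in $W$.

\begin{lem}\label{lem:targets}
Let $\|v\|\le n/2$, and let $c\in\cA_v(\theta,r)$ be generic. Then for some $J\in\mathcal J$ and some $m$, the points $y^J_0,y^J_m,y^J_{m+1}$ lie in three different $c$-territories.
\end{lem}

\textbf{Proof:} Take $u$ and three rays as in the definition of $\cA_v(\theta,r)$, and write $K=v+K(u,\theta,r)$. Let $\Gamma_i$ be the leg $[v,q_i]$ followed by the ray of type $i$. By Lemma~\ref{lem:planar}, these are simple curves from $v$ to infinity which meet only at $v$. They divide the plane into three open regions. For $\{i,j,k\}=\{1,2,3\}$, let $U_k$ be the region bounded by $\Gamma_i\cup\Gamma_j$.

Give each cell the type of its center. A point of type $k$ is joined to $q_k$ by a geodesic whose vertices all have type $k$. This geodesic misses $\Gamma_i\cup\Gamma_j$, and $q_k\notin\overline{U_k}$. Also, a cell of type $k$ meets $\Gamma_i\cup\Gamma_j$ at most in the point $v$. Therefore
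\begin{equation}\label{eq:notk}
\text{no cell of type $k$ meets }\sigma\cap\overline{U_k}.
\end{equation}

The complement of $K$ is connected and misses the three curves. So it lies in one region, say $U_2$, and then $\overline{U_1}\cup\overline{U_3}\subset K$. Since $\|v\|\le n/2$, radial projection from $v$ maps an arc of directions of length $2\theta$ to an arc of $\sigma$ of length at most $4\theta n$. Thus $\sigma\cap K$ lies in the interior of some $J\in\mathcal J$. The initial point of $J$ is in $U_2$, so by \eqref{eq:notk} the type $k$ of $y_0^J$ is $1$ or $3$.

Let $i,j$ be the other two types. The circle $\sigma$ crosses $\Gamma_i$ an odd number of times, and each crossing is an endpoint of exactly one component of $\sigma\cap U_k$. Hence some component has one endpoint on $\Gamma_i$ and the other on $\Gamma_j$. This arc lies in $J$. By Lemma~\ref{lem:planar} it joins a cell of type $i$ to a cell of type $j$, and by \eqref{eq:notk} it meets no cell of type $k$. So two consecutive cells along it have types $i$ and $j$. \qed

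\medskip
\textbf{Proof of Lemma~\ref{lem:count}:} Lemmas~\ref{lem:targets} and~\ref{lem:pack} give
\begin{equation}\label{eq:main}
\sum_{\|v\|\le n/2}|\cA_v(\theta,r)|\le\sum_{J\in\mathcal J}\sum_m8\,T(y_0^J,y_m^J)\,T(y^J_m,y^J_{m+1})\le8\sum_{J\in\mathcal J}\Lambda_J^2 .
\end{equation}

To bound the right side, let $D$ be a disc of radius one and put $\rho=\sup_{x\in D}\|x-q(x)\|$, so that $\pr(\rho>t+1)\le e^{-\pi t^2}$. Let $N$ be the number of points of $Q$ within distance $\rho$ of $D$. If the Voronoi edge between $y$ and $y'$ meets $D$, then $y$ and $y'$ are among these points, and $T(y,y')\le(2\rho)^\alpha$. The circle crosses each Voronoi edge at most twice. So the crossings in $D$ contribute at most $2N^2(2\rho)^\alpha$ to $\Lambda_J$, and this variable has a finite second moment. The arc $J$ is covered by $C\theta n$ such discs. By Minkowski's inequality, $\E\Lambda_J^2\le C(\theta n)^2$.

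Taking expectations in \eqref{eq:main} and using translation invariance, we get
\[
\frac{\pi n^2}4\ \E\sum_{v\in[0,1)^2}|\cA_v(\theta,r)|\le\frac C\theta\,(\theta n)^2 .
\]
This is the stated bound. The sets $\cA_v(\theta,r)$ increase with $r$, so letting $r\to\infty$ and then $\theta\to0$ gives the last claim. \qed

\section{The Deletion Step}\label{sec:delete}

In this section we prove Theorems~\ref{thm:rays}, \ref{thm:busemann} and~\ref{thm:sector}. Let $\Omega_0$ be a measurable set of configurations, of probability one, on which Theorem~\ref{thm:HN1} and the almost sure properties of Section~\ref{sec:prelim} hold and all the sets $\cN_v$ have area zero. We write $\cN_v(Q)$ to show the dependence on the configuration.

The multivariate Mecke formula \cite[Chapter~4]{LP} states that, for measurable $g\ge0$,
\begin{equation}\label{eq:mecke}
\E\sum g\bigl(x_1,\dots,x_k;Q\setminus\{x_1,\dots,x_k\}\bigr)=\int\E\,g(x_1,\dots,x_k;Q)\,dx_1\cdots dx_k,
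\end{equation}
where the sum is over $k$-tuples of distinct points of $Q$. In particular, almost surely
\begin{equation}\label{eq:tolerant}
Q\setminus F\in\Omega_0\quad\text{for every finite }F\subset Q .
\end{equation}
The following lemma tells us which points to delete.

\begin{lem}\label{lem:hole}
Let $\gamma_1,\gamma_2,\gamma_3$ be disjoint rays with a common direction $u$. There are vertices $q_i\in\gamma_i$ and an open disc $D$ such that $q_1,q_2,q_3\in\partial D$ and $D$ contains no vertex of the three tails from $q_1,q_2,q_3$.
\end{lem}

\textbf{Proof:} Choose $R$ so that the three starting points satisfy $x\cdot u<R$. Each ray has a last point on the line $\{x\cdot u=R\}$. Label the rays so that the point for $\gamma_2$ lies between the other two. Then the final part of $\gamma_2$ separates the final parts of $\gamma_1$ and $\gamma_3$ in the half-plane $\{x\cdot u\ge R\}$.

Choose a point $w$ whose distances to the vertex sets of $\gamma_1$ and $\gamma_3$ are equal. Replace $\gamma_2$ by a tail whose vertices are all farther from $w$ than this common distance. Let $X$ be the set of vertices of the three rays. Let $V_i$ be the set of points of the plane for which some nearest point of $X$ belongs to $\gamma_i$. The sets $V_i$ are closed and cover the plane. By Lemma~\ref{lem:planar}, the curve $\gamma_i$ lies in $V_i$ and meets no other $V_j$. Each point of $V_i$ is joined to $\gamma_i$ by a segment in $V_i$, so $V_i$ is path-connected. By construction, $w\in V_1\cap V_3$.

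We claim that $V_1\cap V_2\ne\emptyset$. For large $t$, take points $x_1,x_2$ of the curves $\gamma_1,\gamma_2$ on the line $\{x\cdot u=t\}$. Both are within $o(t)$ of $tu$, and within $o(t)$ of $X$ by Lemma~\ref{lem:planar}. Let $z$ be the last point of the segment $[x_1,x_2]$ that belongs to $V_1$. Since $x_2\notin V_1$, the point $z$ also belongs to $V_2$ or $V_3$.

Suppose that $z\in V_3$. The segments from $z$ to its nearest vertices on $\gamma_1$ and $\gamma_3$ form a curve in $V_1\cup V_3$. This curve stays within $o(t)$ of $tu$ and joins the final parts of $\gamma_1$ and $\gamma_3$. For large $t$ it must therefore meet the retained tail of $\gamma_2$, which is impossible. So $z\in V_2$, proving the claim. In the same way, $V_2\cap V_3\neq\emptyset$.

We can now map the boundary of a triangle continuously into the plane so that the sides $[z_1,z_2]$, $[z_2,z_3]$, $[z_3,z_1]$ go into $V_1$, $V_2$, $V_3$ respectively. Extend the map continuously to the triangle, and apply Lemma~\ref{lem:top}(ii) to the preimages of the $V_i$. This gives a point $v\in V_1\cap V_2\cap V_3$. The largest open disc centered at $v$ that misses $X$ has the required properties. \qed

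We use the lemma as follows. Let $F\subset Q$ be a finite set which contains $Q\cap D$ and no vertex of the three tails. Then the center $v$ of $D$ is a Voronoi vertex of $Q\setminus F$, with neighbors $q_1,q_2,q_3$. Deleting $F$ leaves passage times along the tails unchanged and can only increase the others. Hence
\begin{equation}\label{eq:transfer}
\begin{gathered}
\text{if }\ c_j+T(q_j,x)\le c_i+T(q_i,x)\ \text{ for all $i,j$ and all $x$ on the tail of $\gamma_j$,}\\
\text{then }\ c\in\cN_v(Q\setminus F).
\end{gathered}
\end{equation}
Here $T$ is computed in $Q$. By applying the lemma to tails, we can place the $q_i$ as far along the rays as we wish.

\subsection{Rays from a finite set}

\textbf{Proof of Theorem~\ref{thm:rays}:} Suppose that three distinct $S$-rays $\gamma_1,\gamma_2,\gamma_3$ have the same direction. They have disjoint tails. Apply Lemma~\ref{lem:hole} so far along them that, for $i=1,2$, the vertex $x_i$ preceding $q_i$ on $\gamma_i$ is not its starting point and lies on neither of the other rays. Let $\pi_i$ be the part of $\gamma_i$ up to $q_i$, and let $c_i=T(\pi_i)$. For $x$ on the tail of $\gamma_j$,
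\[
c_j+T(q_j,x)=T(S,x)\le c_i+T(q_i,x).
\]
So \eqref{eq:transfer} applies with $F=(Q\cap D)\cup\{x_1,x_2\}$.

For $k\ge2$, let $g_k(x_1,\dots,x_k;Q')$ be the indicator that $Q'\in\Omega_0$ and that there are a Voronoi vertex $v$ of $Q'$ and self-avoiding paths $\pi_1,\pi_2,\pi_3$ in $Q'\cup\{x_1,\dots,x_k\}$ such that:
\begin{itemize}
\item the paths end at the three neighbors of $v$, labelled accordingly;
\item for $i=1,2$, the point $x_i$ is an interior vertex of $\pi_i$ and is on neither of the other paths;
\item $(T(\pi_1),T(\pi_2),T(\pi_3))\in\cN_v(Q')$.
\end{itemize}
By \eqref{eq:tolerant} and the first paragraph, on the event that the theorem fails, almost surely the sum in \eqref{eq:mecke} with $g=g_k$ is positive for some $k$. So it suffices to show that the right side of \eqref{eq:mecke} vanishes.

Fix $Q'\in\Omega_0$ and $x_3,\dots,x_k$. There are countably many choices for $v$ and for the lists of vertices of the three paths. For each choice, $T(\pi_3)$ does not depend on $(x_1,x_2)$, while
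\[
T(\pi_i)=t_i+\|x_i-a_i\|^\alpha+\|x_i-a_i'\|^\alpha,\qquad i=1,2,
\]
with $t_i,a_i,a_i'$ fixed. This is a strictly convex $C^1$ function of $x_i$, so its gradient vanishes at only one point. The map $(x_1,x_2)\mapsto(T(\pi_1),T(\pi_2),T(\pi_3))\in W$ is therefore a submersion outside a closed null set. Since $|\cN_v(Q')|=0$, the preimage of $\cN_v(Q')$ is null. Hence $g_k=0$ for almost every $(x_1,x_2)$. \qed

\subsection{Busemann functions}

\textbf{Proof of Theorem~\ref{thm:busemann}:} (i) Suppose that three rays with the same direction have pairwise inequivalent Busemann functions. Apply Lemma~\ref{lem:hole} so far along them that Lemma~\ref{lem:open} holds, and take $F=Q\cap D$. By \eqref{eq:transfer}, $\cN_v(Q\setminus F)$ contains a nonempty open set. This contradicts \eqref{eq:tolerant}.

(ii) Let $u\in\Xi$. By Lemma~\ref{lem:open} with $m=2$, there are $q_1,q_2\in Q$, a rational number $a$, and rays from $q_1$ and $q_2$ with direction $u$, such that $T(q_1,\cdot)-T(q_2,\cdot)$ is less than $a$ on the first ray and greater than $a$ on the second. By Lemma~\ref{lem:top}(i), a given triple $(q_1,q_2,a)$ can serve at most three directions. There are countably many triples.

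(iii) Let $H$ be a subsequential limit; it is Lipschitz. Fix $x\in Q$. By Lemma~\ref{lem:limit}, along a further subsequence the geodesics from $x$ to $q(y_n)$ converge to a ray $\gamma_x$ with direction $u$. Along this ray $H$ decreases by exactly the passage time, so $H-B_{\gamma_x}$ equals $H(x)$ on it. Lemma~\ref{lem:sup} gives $H\le B_{\gamma_x}+H(x)$ everywhere, with equality at $x$. Thus
\[
H=\inf_{x\in Q}\,[B_{\gamma_x}+H(x)],
\]
and each function in the infimum is equivalent to $B_u$ or $B_u'$. If $u\notin\Xi$, the normalization $H(q(0))=0$ determines $H$. Every subsequence has a pointwise convergent subsequence, so the full limit exists. \qed

\subsection{Competition}

\textbf{Proof of Theorem~\ref{thm:sector}:} For $t\in S$, let $\Theta_t$ be the set of directions of $S$-rays from $t$. By Lemma~\ref{lem:limit}, $\Theta_t$ is closed and contains every limiting direction of the territory of $t$. Suppose that the territory of $s$ is infinite. If $\bigcup_{t\ne s}\Theta_t$ is not the whole circle, its complement contains a closed arc of positive length. The sector over this arc contains only finitely many points of the other territories, as required.

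Suppose instead that $\bigcup_{t\ne s}\Theta_t$ is the whole circle. Let $\gamma$ be an $S$-ray from $s$, with direction $u$. Take $S$-rays $\gamma_k^+$ and $\gamma_k^-$ from points other than $s$, whose directions $u_k^\pm\ne u$ approach $u$ from opposite sides. Along a subsequence they converge to $S$-rays $\gamma^\pm\ne\gamma$ with direction $u$. By Theorem~\ref{thm:rays}, $\gamma^+=\gamma^-$.

Let $x$ be a vertex far along this ray. For large $k$, both $\gamma_k^+$ and $\gamma_k^-$ pass through $x$; let $A$ be the union of their tails from $x$. By Theorem~\ref{thm:HN1}(iii), if $x$ is far enough then $A\subset\{z:z\cdot u>s\cdot u\}$. So $A$ is disjoint from $A'=\gamma\cup\{s-\lambda u:\lambda\ge0\}$. But $u_k^-,u,u_k^+,-u$ are in cyclic order, contradicting Lemma~\ref{lem:top}(i). \qed

\section{The Tiling Step}\label{sec:tile}

For a fixed direction $u$, let $H_u$ be the Busemann function of the ray from $q(0)$ with direction $u$. By Theorem~\ref{thm:HN2}(ii), almost surely every ray with direction $u$ has a Busemann function equivalent to $H_u$. We first prove the exact version of Lemma~\ref{lem:pack}, and then deduce Theorem~\ref{thm:sum}.

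\begin{lem}\label{lem:tile}
Let $u_1,u_2,u_3$ be distinct fixed directions, let $\Delta$ be the triangle they span, and let $H=(H_{u_1},H_{u_2},H_{u_3})$. Then
\[
\E\sum_{v\in[0,1)^2}|\cS_v(H)|=2\mu^2|\Delta| .
\]
\end{lem}

\textbf{Proof:} In this proof, $o(n)$ is meant in probability. Apply Theorem~\ref{thm:HN1}(ii) about each point of an $\eps n$-net of the disc of radius $n$, and use the triangle inequality. This gives
\begin{equation}\label{eq:uniform}
\sup_{\|x\|,\|y\|\le n}\bigl|T(x,y)-\mu\|x-y\|\bigr|=o(n).
\end{equation}

Fix $u$, a point $x\in\R^2$ and a large $R$. The ray from $q(0)$ with direction $u$ has a vertex $p=Rnu+o(n)$. By \eqref{eq:uniform},
\[
H_u(q(nx))\le T(nx,p)-T(0,p)=\mu n(\|x-Ru\|-R)+o(n).
\]
Letting $R\to\infty$ gives $H_u(q(nx))\le-\mu n\,x\cdot u+o(n)$. By translation invariance, $H_u(q(nx))$ has the law of $-H_u(q(-nx))$, so the reverse inequality holds too. Since $H_u$ is Lipschitz, a finite net and \eqref{eq:uniform} now yield
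\begin{equation}\label{eq:linear}
\max_{q\in Q,\ \|q\|\le2n}|H_u(q)+\mu\,q\cdot u|=o(n).
\end{equation}

Define a linear map $L:\R^2\to W$ by $Lx=(-\mu\,x\cdot u_j)_{j=1}^3$. It multiplies areas by $\mu^2|\det(u_1-u_3,u_2-u_3)|=2\mu^2|\Delta|$. Let $D_n$ be the closed disc of radius $n$ about the origin, and fix $\eps>0$. We establish three facts.

\emph{The sets $\cP_v(H)$ are disjoint.} If $x\in Z_j(\ell)$, then the ray from $x$ with direction $u_j$ stays in $Z_j(\ell)$. Suppose that $\ell\in\cP_v(H)\cap\cP_{v'}(H)$ with $v\ne v'$. For each $j$, the rays with direction $u_j$ from the neighbors of $v$ and $v'$ in $Z_j(\ell)$ coalesce. With the two legs, they form a tree joining $v$, $v'$ and $\infty$. The three trees meet only at these three points, so they embed $K_{3,3}$ in the sphere. This is impossible.

\emph{With probability tending to one, $\cP_v(H)\subset LD_{(1+\eps)n}$ for all $v\in D_n$.} Indeed, by \eqref{eq:range}, \eqref{eq:void} and \eqref{eq:linear}, the set $\cP_v(H)$ lies within $o(n)$ of $Lv$, uniformly in $v\in D_n$.

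\emph{With probability tending to one, the sets $\cP_v(H)$ with $v\in D_n$ cover almost all of $LD_{(1-\eps)n}$.} Let $\ell=Lx$ with $x\in D_{(1-\eps)n}$. Outside countably many lines of such $\ell$, the sets $Z_j(\ell)$ cover $Q$. Let $R_j$ be the union of the cells of the points of $Z_j(\ell)$. Consider the triangle with corners $z_j=x-\delta nL^{-1}e_j$, where $e_j\in W$ is the class of the $j$th coordinate vector. For small fixed $\delta>0$, it lies in $D_n$.

If $z$ is in this triangle and in the cell of $q$, then by \eqref{eq:void} and \eqref{eq:linear},
\[
H(q)-\ell=L(z-x)+o(n)\quad\text{in }W,
\]
uniformly in $x$ and $z$. On the side $[z_i,z_j]$, the remaining coordinate $k$ of $L(z-x)$ exceeds the smaller of the other two by at least $\delta n/2$. Hence this side misses $R_k$. Lemma~\ref{lem:top}(ii) gives a point $v\in R_1\cap R_2\cap R_3$ in the triangle. It is a Voronoi vertex, and $\ell\in\cP_v(H)$.

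These three facts and Lemma~\ref{lem:dual} show that
\[
\frac1{\pi n^2}\sum_{v\in D_n}|\cS_v(H)|\to2\mu^2|\Delta|\qquad\text{in probability.}
\]
The set $\cS_v(H)$ does not depend on the additive normalization of the $H_{u_j}$. So the summands define a stationary ergodic random measure, and the ergodic theorem identifies the limit with the expectation in the lemma. \qed

\medskip
\textbf{Proof of Theorem~\ref{thm:sum}:} Let $I_m=\{u_0,\dots,u_{2^m}\}$ be the points dividing $I$ into $2^m$ equal arcs, in order; if $\theta=2\pi$, the last equals the first. Let $I_\infty=\bigcup_mI_m$. Fix a Voronoi vertex $v$. For almost every $c$, the territories are disjoint and, for each $u\in I_\infty$, the function $i\mapsto c_i+H_u(q_i)$ has a unique minimizer. Call it the \emph{type} of $u$. We consider only such $c$.

There is a $c$-ray of type $i$ with direction $u\in I_\infty$ if and only if $u$ has type $i$. The ``if'' part is the last display in the proof of Lemma~\ref{lem:open}. For the converse, let $x\to\infty$ along the ray in the inequality $c_i+T(q_i,x)\le c_j+T(q_j,x)$.

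We also have the following separation property.
\begin{itemize}
\item[($*$)] If $w\ne w'$ are directions of $c$-rays of type $i$, then one of the two open arcs between them contains no direction of a $c$-ray of another type.
\end{itemize}
This follows from Lemma~\ref{lem:top}(i), because the other two territories are joined by two legs of $Y_v$.

Let $\cC_v^m$ be the set of $c$ for which all three types occur in $I_m$. For such $c$, property ($*$) shows that each type occupies a cyclic interval of $I_m$. So there is exactly one $k$ for which $u_0,u_k,u_{k+1}$ have three different types. Hence, up to a null set, $\cC_v^m$ is the disjoint union over $k$ of the sets $\cS_v(H_{u_0},H_{u_k},H_{u_{k+1}})$. The corresponding triangles partition the convex hull of $I_m$. By Lemma~\ref{lem:tile},
\begin{equation}\label{eq:polygon}
\E\sum_{v\in[0,1)^2}|\cC_v^m|=2\mu^2\,|\operatorname{conv}I_m|\ \longrightarrow\ \mu^2(\theta-\sin\theta)\qquad\text{as }m\to\infty .
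\end{equation}

The sets $\cC_v^m$ increase with $m$ and are contained in $\cC_v(I)$. Suppose that $c\in\cC_v(I)$ belongs to none of them. Then some type, say $2$, does not occur in $I_\infty$, although it has a ray with direction $w\in I\setminus I_\infty$. Let $w^-,w^+$ be the consecutive points of $I_m$ on either side of $w$. If their types differ, they are $1$ and $3$. If they have the same type, say $1$, then by ($*$) the direction of any ray of type $3$ lies in the closed arc $[w^-,w^+]$ containing $w$. In both cases, all three types have rays with directions in this arc. Since $m$ is arbitrary, $c\in\cN_v$.

By Lemma~\ref{lem:count}, $|\cC_v^m|$ therefore increases to $|\cC_v(I)|$. The theorem follows from \eqref{eq:polygon} and monotone convergence. \qed

\section{The Lattice Model}\label{sec:lattice}

In this section $T$ is the lattice passage time, with weights as in Theorem~\ref{thm:lattice}. Almost surely geodesics exist \cite{ADH}, and paths with different edge sets have different passage times. Let $G$ be the union of all geodesics. The cells are now the closed unit squares centered at lattice points, and again an edge meets only the cells of its endpoints. Lemmas~\ref{lem:sup}, \ref{lem:open} and~\ref{lem:dual} are unchanged.

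Voronoi vertices are replaced by the following objects. A \emph{tripod} $Y$ consists of three distinct vertices $q_1,q_2,q_3$, a segment from each $q_i$ to the center of an adjacent face, and a tree in the dual lattice which contains these centers and has no other leaves. It is a union of three arcs from one point $v$ to the $q_i$. There are countably many tripods. Let $E_Y$ be the finite set of lattice edges crossed by $Y$, and call $Y$ \emph{free} if no edge of $E_Y$ belongs to $G$. Define $\cA_Y(\theta,r)$ and $\cN_Y$ as in Section~\ref{sec:count}.

\begin{lem}\label{lem:latticecount}
Almost surely, $|\cN_Y|=0$ for every free tripod $Y$.
\end{lem}

\textbf{Proof:} Fix $Y$, and choose an integer $b$ so that its translates by $b\Z^2$ are disjoint. The free translates form a plane graph together with $G$, so Lemma~\ref{lem:pack} holds for the sum over them.

Take $n$ large, and such that $\sigma$ and the arcs $J$ are in general position with respect to the lattice and the cells. For translates with $\|v\|\le n/2$, no cell meeting $\sigma$ meets the tripod. So \eqref{eq:notk} holds, and the proof of Lemma~\ref{lem:targets} applies to each such free translate. Thus \eqref{eq:main} holds for the sum over them.

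Each $\Lambda_J$ is at most a sum of $C\theta n$ edge weights, so $\E\Lambda_J^2=O(\theta^2n^2)$. The number of translates with $\|v\|\le n/2$ is of order $n^2/b^2$. Hence
\[
\E\bigl[\,|\cA_Y(\theta,r)|\,;\ Y\text{ is free}\bigr]=O(b^2\theta),
\]
uniformly in $r$. Let $r\to\infty$ and then $\theta\to0$. \qed

\medskip
\textbf{Proof of Theorem~\ref{thm:lattice}:} Fix a tripod $Y$ and a finite set of edges $F\supset E_Y$. Define $\cN_Y^F$ like $\cN_Y$, but using only rays with no edge in $F$. This set can only grow when weights in $F$ are increased. Let $\widehat\cN_Y^F$ be its union over all values of the weights in $F$. It depends only on the weights outside $F$. We claim that
\begin{equation}\label{eq:hat}
|\widehat\cN_Y^F|=0\quad\text{almost surely.}
\end{equation}

Since the dual edges of $Y$ form a finite tree, the lattice remains connected when $E_Y$ is removed. So $Y$ is free as soon as the weights in $E_Y$ are large enough in terms of the others. The weights are unbounded. Therefore, conditionally on the weights outside $F$, for each $m$ there is positive probability that $Y$ is free and all weights in $F$ exceed $m$. By Lemma~\ref{lem:latticecount}, for almost every choice of the weights outside $F$ and for each $m$, there is thus a choice of weights in $F$, all exceeding $m$, for which $\cN_Y^F$ is null. Monotonicity gives \eqref{eq:hat}.

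Now consider three disjoint rays starting at $q_1,q_2,q_3$. The dual lattice remains connected after removing the dual edges that cross them. Otherwise the boundary of a dual component would be a nonempty set of edges of the rays in which every vertex has even degree. This is impossible, as one sees from the first such edge along one of the rays. So there is a tripod $Y$ with ends $q_1,q_2,q_3$ such that $E_Y$ contains no edge of the rays.

Suppose that three rays with a common direction have pairwise inequivalent Busemann functions. Choose $Y$ as above for the tails given by Lemma~\ref{lem:open}. Then $\widehat\cN_Y^{E_Y}$ contains a nonempty open set, contradicting \eqref{eq:hat}.

Finally, suppose that three distinct $S$-rays have a common direction. Cut them into initial paths $\pi_i$ and disjoint tails, so far along that for $i=1,2$ the last edge $f_i$ of $\pi_i$ is on neither of the other rays. Choose $Y$ for the tails, and put $F=E_Y\cup\{f_1,f_2\}$. As in the proof of Theorem~\ref{thm:rays},
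\[
(T(\pi_1),T(\pi_2),T(\pi_3))\in\widehat\cN_Y^F .
\]
For fixed $Y,\pi_1,\pi_2,\pi_3$, condition on all weights except those of $f_1$ and $f_2$. The left side then has a density on $W$, while the right side is a fixed null set. So this event has probability zero. There are only countably many choices of $Y,\pi_1,\pi_2,\pi_3$, and the theorem follows. \qed

\end{document}
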